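\documentclass[fleqn,oneside]{article}
\usepackage{indentfirst}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\ZZ{{\mathbb{Z}}}
\def\QQ{{\mathbb{Q}}}
\def\U{{\mathcal U}}
\def\F{{\mathcal F}}
\def\Lie{{\mathcal L}}
\def\g{{\mathfrak g}}
\def\aa{{\mathfrak a}}
\def\dat{{\mathfrak d}}
\def\HH{H\!H}
\def\HC{H\!C}
\def\CP{C\!P}
\def\dd{{\mathrm d}}
\def\dlog{\operatorname{dlog}}
\let\ot\otimes
\let\eps\varepsilon
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Frac}{Frac}

\title{Hochschild homology and the birational classification\\
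of enveloping algebras of solvable Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}

The skew field of fractions $D(\g)$ of an enveloping algebra $\U(\g)$ has been
studied since Gelfand and Kirillov \cite{GK} showed that it is a Weyl skew
field when $\g$ is nilpotent. The same is true for algebraic solvable Lie
algebras \cite{BGR}, \cite{Jos}, \cite{McC1}. It is false for general solvable
ones, as was already observed in \cite{GK} for the three-dimensional algebras
$\g_\alpha$ defined by $[t,y]=y$, $[t,z]=\alpha z$, with $\alpha$ irrational.
This leaves the problem of classifying the skew fields that occur.

McConnell proved in \cite{McC1} that every prime quotient of a solvable
enveloping algebra has a simple localization of an explicit form, and he
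studied isomorphisms between these simple algebras in \cite{McC2}. Much less is
known about their skew fields. Alev, Dumas and Lecoutre \cite{ADL} showed that
$D(\g_\alpha)\cong D(\g_{\alpha'})$ when $\alpha$ and $\alpha'$ are in the same
orbit of $GL_2(\ZZ)$, and obtained a converse for isomorphisms compatible with
a valuation. To our knowledge the question for arbitrary isomorphisms has
remained open, even in dimension three.

In this article we solve the problem for all solvable Lie algebras and all
prime ideals. Over its center, such a skew field is determined by an integer, a
lattice, two subspaces and a bivector, and these are invariants of it.

Our method comes from the work of Farinati, Solotar and Su\'arez-\'Alvarez
\cite{FSS} on generalized Weyl algebras. They compute Hochschild homology from a
small resolution, discard the non-zero weights with a homotopy which inserts an
element into a chain,and tell automorphisms apart by their action on the result. We apply this to
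skew fields. An isomorphism between skew fields need not respect any given
filtration, but it must preserve the top Hochschild homology group, which is a
line. Iterating the insertion homotopy, we compute the position of this line in
cyclic homology. The reduction to weight zero then carries the answer to a
commutative field, where residues can be taken.

Several other ideas are borrowed. The reduction to weight zero in cyclic
homology goes back to Goodwillie \cite{Goo} and Block \cite{Blo}, and the
homotopy formulas we use are in \cite{Get} and \cite{Tsy}. The exponential in
Proposition \ref{prop:class} is what one expects from the algebraic index
theorem \cite{NT}. Leading terms of units were used for quantum skew fields in
\cite{AD}, and logarithms of symbols appear as derivations in \cite{KK}.

\medskip

The contents are arranged as follows.

In section \ref{sect:def} we recall McConnell's algebras, define the invariants
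and state the main theorems.

In section \ref{sect:normal} we show that the invariants determine the skew
field, and we introduce a filtration.

Section \ref{sect:class} contains the resolution and the computation of the
fundamental class in cyclic homology.

In section \ref{sect:weight} we construct a residue map on the cyclic homology
of the skew field. We use it in section \ref{sect:proof} to prove the first
theorem.

Finally, in section \ref{sect:apps} we return to Lie algebras. We prove the
second theorem and make it explicit in some families, one of which contains the
$\g_\alpha$.

All fields have characteristic zero. Until section \ref{sect:apps}, tensor
products, differential forms and homology groups are taken over a field $K$,
which need not be algebraically closed.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{McConnell algebras}\label{sect:def}

A \emph{datum} over $K$ is a triple $\dat=(V,\delta,\Gamma)$, where $V$ is a
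finite dimensional vector space, $\delta$ is an alternating form on $V$, and
$\Gamma$ is a finitely generated subgroup of $V^*$. We require that no non-zero
vector in the radical of $\delta$ be annihilated by $\Gamma$.

The algebra $A=A(\dat)$ is generated by $V$ and by the group algebra
$K\Gamma=\bigoplus_{\gamma\in\Gamma}Kx^\gamma$, with relations
  \[
  [v,w]=\delta(v,w),\qquad [v,x^\gamma]=\gamma(v)x^\gamma
  \qquad (v,w\in V,\ \gamma\in\Gamma).
  \]
It is an iterated Ore extension of $K\Gamma$, hence a Noetherian domain. We
write $D=D(\dat)$ for its skew field of fractions, and we put
  \[
  d=\dim V+\rk\Gamma .
  \]
Direct sums of data correspond to tensor products of algebras.

\medskip

\noindent\textbf{Examples:}
\begin{enumerate}
\item If $\Gamma=0$, then $\delta$ is symplectic and $A$ is a Weyl algebra
$A_n(K)$. In this case $D$ is called a Weyl skew field.
\item If $V=Kh$ and $\Gamma=\ZZ\gamma$ with $\gamma(h)=1$, then
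$A=A_1(K)[x^{-1}]$, with $h=x\partial_x$. This is the generalized Weyl algebra
over $K[h]$ with defining polynomial $1$.
\item If $V=Kt$ and $\Gamma=\ZZ+\ZZ\alpha\subset K=V^*$ with $\alpha\notin\QQ$,
then $A=\U(\g_\alpha)[y^{-1},z^{-1}]$.
\end{enumerate}

Let $\Gamma_K=\Gamma\ot_\ZZ K$ and define $\omega:V\to\Gamma_K^*$ by
$\omega(v)(\gamma)=\gamma(v)$. Let $V_0$ be the kernel of $\omega$ and let $V_1$
be the orthogonal of $V_0$ for $\delta$. We define subspaces
$L_0\subseteq L\subseteq\Gamma_K$ by their annihilators:
  \[
  L_0^\perp=\omega(V),\qquad L^\perp=\omega(V_1).
  \]
Thus $L_0$ is the space of linear relations among the elements of $\Gamma$ in
$V^*$, and $L_0\cap\Gamma=0$. The form $\delta$ descends to
$V_1/(V_0\cap V_1)\cong L^\perp=(\Gamma_K/L)^*$, where it defines an element
  \[
  \beta\in\Lambda^2(\Gamma_K/L).
  \]
There is a smallest direct summand $\Gamma^t$ of $\Gamma$ such that
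$L\subseteq\Gamma^t_K$ and $\beta\in\Lambda^2(\Gamma^t_K/L)$, because these
conditions are stable under intersection. The \emph{type} of $\dat$ is the
quadruple $(\Gamma^t,L_0,L,\beta)$, and we call $\dat$ \emph{reduced} if
$\Gamma^t=\Gamma$. An isomorphism of types is an isomorphism of lattices whose
$K$-linear extension matches the other three entries. We use primes for the
objects attached to a second datum $\dat'$.

We can now state our two main results.

\begin{teo}\label{thm:main}
Let $\dat$ and $\dat'$ be data over $K$. The $K$-algebras $D(\dat)$ and
$D(\dat')$ are isomorphic if and only if $d=d'$ and the types of $\dat$ and
$\dat'$ are isomorphic. In particular, $D(\dat)$ is a Weyl skew field over $K$
if and only if $L=0$ and $\beta=0$.
\end{teo}

Let $k$ be algebraically closed, $\g$ a finite dimensional solvable Lie algebra
over $k$, and $P$ a prime ideal of $\U(\g)$. McConnell's theorem (\cite{McC1};
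see also \cite[Ch.~14, \S\S8--9]{MR}) says that the localization of $\U(\g)/P$
at its non-zero $\ad\g$-eigenvectors has as center a field $K$, and that it is
isomorphic to $A(\dat)$ for a datum $\dat$ over $K$. We call $(K,\dat)$ a datum
of $P$.

\begin{teo}\label{thm:lie}
Let $\g$ and $\g'$ be finite dimensional solvable Lie algebras over $k$, and let
$P\subset\U(\g)$ and $P'\subset\U(\g')$ be prime ideals with data $(K,\dat)$ and
$(K',\dat')$. The skew fields $\Frac(\U(\g)/P)$ and $\Frac(\U(\g')/P')$ are
isomorphic over $k$ if and only if $d=d'$ and there are a $k$-isomorphism
$\vartheta:K'\to K$ and an isomorphism of lattices $M:\Gamma'^{\,t}\to\Gamma^t$
such that $M\ot\vartheta$ carries $L_0'$, $L'$, $\beta'$ to $L_0$, $L$, $\beta$.
\end{teo}

The case $P=0$ is that of $D(\g)$. When $P$ is primitive, $K=k$ and the
criterion involves only linear algebra and the lattices.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
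\section{A normal form and a filtration}\label{sect:normal}

\subsection{The normal form}

The following lemma is linear algebra of the kind found in \cite{McC2}.

\begin{lem}\label{lem:normal}
Let $\Gamma$ be a lattice, $L_0\subseteq L\subseteq\Gamma_K$ subspaces with
$L_0\cap\Gamma=0$, and $\beta\in\Lambda^2(\Gamma_K/L)$. Fix a complement $S$ of
$L^\perp$ in $L_0^\perp$. For $n\geq0$ consider the orthogonal sum
  \begin{equation}\label{eq:normal}
  V=K^{2n}\oplus(S\oplus S^*)\oplus L^\perp ,
  \end{equation}
with the standard symplectic forms on the first two summands and $\beta$ on the
third. Let $\omega$ be the inclusion on $S\oplus L^\perp$ and zero on
$K^{2n}\oplus S^*$. This is a datum with invariants $(\Gamma,L_0,L,\beta)$, and
every datum with these invariants is of this form for some $n$.
\end{lem}

\begin{proof}
In \eqref{eq:normal} we have $V_0=K^{2n}\oplus S^*$ and $V_1=S^*\oplus L^\perp$,
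and the first assertion follows.

Conversely, a complement of $V_0\cap V_1$ in $V_0$ is symplectic and killed by
$\omega$. It splits off as the summand $K^{2n}$, so we may assume that
$V_0\subseteq V_1$. As $V_0$ meets the radical of $\delta$ trivially, $\delta$
gives a perfect pairing between $V_0$ and $V/V_1\cong L_0^\perp/L^\perp$. Lift
$S$ along $\omega$ to a subspace of $V$. Adding a linear map with values in
$V_0$, we can make the lift isotropic. Together with $V_0$ it then spans a copy
of $S\oplus S^*$. The orthogonal of this copy is a complement of $V_0$ in $V_1$,
so $\omega$ identifies it with $L^\perp$, endowed with the form $\beta$.
\end{proof}

\begin{prop}\label{prop:suff}
Every $D(\dat)$ is the skew field of a reduced datum with the same type and the
same $d$. If $d=d'$ and the types are isomorphic, then $D(\dat)\cong D(\dat')$.
\end{prop}

\begin{proof}
Write $\Gamma=\Gamma^t\oplus\ZZ^s$. By Lemma \ref{lem:normal}, $\dat$ is the
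direct sum of a datum with invariants $(\Gamma^t,L_0,L,\beta)$ and of $s$ copies
of Example 2. Replacing each copy of $A_1(K)[x^{-1}]$ by $A_1(K)$ changes
neither the skew field, nor the type, nor $d$, and it gives a reduced datum. By
the lemma again, a reduced datum is determined by its type and by $n$, and $n$
is determined by the type and $d$.
\end{proof}

\subsection{The filtration}

Choose a maximal isotropic subspace $Q$ of $V_0$ and put $\aa=V/Q$. The
subalgebra $O=\Sym(Q)\ot K\Gamma$ of $A$ is commutative. We filter $A$ by giving
degree $0$ to $O$ and degree at most $1$ to $V$, so that
$\gr A=O\ot\Sym(\aa)$. The degree extends to $D$ by
$\deg(ab^{-1})=\deg a-\deg b$, and $\gr D$ is the localization of $\gr A$ at its
non-zero homogeneous elements. It is therefore a localization of a smooth
commutative algebra of dimension $d$. We write $F$ for its field of fractions
and $\bar a\in\gr D$ for the symbol of $a\in D^\times$.

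The commutator induces on $\gr D$ a Poisson bracket of degree $-1$, which
extends to $F$. It vanishes on $O\times O$ and on $\aa\times\aa$, and it
satisfies $\{v,x^\gamma\}=\gamma(v)x^\gamma$ and $\{v,q\}=\delta(v,q)$ for
$v\in\aa$ and $q\in Q$.

We regard $\Gamma_K\oplus Q$ as a space of closed $1$-forms on $F$, by
$\gamma\mapsto\dlog x^\gamma$ and $q\mapsto\dd q$. Let
$N\subseteq\Gamma_K\oplus Q$ be the subspace killed by the derivations
$\{v,-\}$, $v\in\aa$. By definition $N\cap\Gamma_K=L_0$.

\begin{lem}\label{lem:casimir}
The Poisson center of $F$ and the center of $D$ are equal to $K$. A closed
$1$-form on $F$ which vanishes on all the derivations $\{f,-\}$, $f\in F$,
belongs to $N$.
\end{lem}

\begin{proof}
The map $\aa\to(\Gamma_K\oplus Q)^*$ is injective, by the maximality of $Q$.
Hence the derivations $\{x^\gamma,-\}$ and $\{q,-\}$ span over $F$ all the
derivations of $F$ over $\Frac O$. It follows that the $1$-forms killed by all
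the $\{f,-\}$ are the elements of $F\ot N$, and that a Poisson central element
$f$ lies in $\Frac O$ and is killed by $\aa$.

The generalized weight spaces of $\aa$ in $O$ are the $\Sym(Q)x^\gamma$. The map
$\aa\to Q^*$ is onto, since $Q$ meets the radical of $\delta$ trivially, so
$\aa$ acts on $\Sym(Q)$ through all derivations with constant coefficients.
Therefore $O^\aa=K$, and every non-zero $\aa$-stable ideal of $O$ contains a unit
$x^\gamma$. Applied to the ideal $\{g\in O:gf\in O\}$, this gives $f\in K$.

The symbol of a non-zero central element $z\in D$ is Poisson central, so it is a
scalar $c$. Then $z-c$ is central and of negative degree, so it is zero.

Finally let $\eta=\sum g_j\eta_j$ be closed, with $(\eta_j)$ a basis of $N$ and
$g_j\in F$. Contracting $\dd\eta=0$ with $\{f,-\}$ gives
$\sum\{f,g_j\}\eta_j=0$ for every $f$. So the $g_j$ are in $K$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
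\section{A resolution for $A$ and the fundamental class}\label{sect:class}

\subsection{The top Hochschild homology group}

\begin{prop}\label{prop:top}
We have $\dim_K\HH_d(D)=1$, and $\HH_j(D)=0$ for $j>d$.
\end{prop}

\begin{proof}
In $A^e=A\ot A^{\mathrm{op}}$ the elements $v\ot1-1\ot v$ and
$x^\gamma\ot x^{-\gamma}$ commute with one another. They define a homomorphism
$H\to A^e$ from the commutative algebra $H=\Sym(V)\ot K\Gamma$. Using bases of
ordered monomials one sees that $a\ot h\mapsto(a\ot1)h$ is a bijection
$A\ot H\to A^e$. So $A^e$ is free over $H$, and $A^e\ot_HK\cong A$ for the
augmentation $v\mapsto0$, $x^\gamma\mapsto1$. The Koszul resolution of $K$ over
$H$ then induces a resolution of bimodules
  \[
  0\to A\ot\Lambda^dW\ot A\to\cdots\to A\ot W\ot A\to A\ot A\to A\to0,
  \qquad W=V\oplus\Gamma_K .
  \]
Since $D$ is an Ore localization of $A$, we have $\HH_*(D)=H_*(A,D)$. This is the
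Koszul homology of the $d$ commuting operators $a\mapsto[a,v]$ and
$a\mapsto x^{-\gamma}ax^\gamma-a$ on $D$, where $v$ and $\gamma$ run over bases.
It vanishes above degree $d$. In degree $d$ it is the common kernel of these
operators, that is, the center $K$ of $D$.
\end{proof}

\subsection{The homotopy operators}

For an algebra $R$, let $C_n(R)=R\ot(R/K)^{\ot n}$ be the normalized Hochschild
chains, with the operators $b$ and $B$; see \cite{Lod}. The complex
$\CP(R)=\prod_nC_n(R)$ is graded by the parity of $n$ and has differential
$\partial=b+B$. Cyclic homology is computed by the complex with terms
$CC_j(R)=\bigoplus_{i\geq0}C_{j-2i}(R)$. A cycle of $\CP(R)$ with the parity of
$j$ gives a class in $\HC_j(R)$ when we drop the components with $n>j$, and a
boundary gives zero. For commutative $R$ we use the map
$\mu(a_0,\dots,a_n)=\frac1{n!}a_0\,\dd a_1\cdots\dd a_n$, which satisfies
$\mu b=0$ and $\mu B=\dd\mu$.

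Let $a\in R$, let $\xi$ be a derivation of $R$, and let $c=(a_0,\dots,a_n)$. Put
  \begin{align*}
  \Lie_\xi c&=\sum_{0\leq j\leq n}(a_0,\dots,\xi a_j,\dots,a_n),\\
  s_ac&=\sum_{0\leq j\leq n}(-1)^j(a_0,\dots,a_j,a,a_{j+1},\dots,a_n),\\
  I_\xi c&=(a_0\,\xi a_1,a_2,\dots,a_n)
    +\sum_{1\leq j\leq l\leq n}(-1)^{n(l+1)}
    (1,a_{l+1},\dots,a_n,a_0,\dots,\xi a_j,\dots,a_l),\\
  J_ac&=(a_0a,a_1,\dots,a_n)
    +\sum_{0\leq j\leq l\leq n}(-1)^{nl+l+j}
    (1,a_{l+1},\dots,a_n,a_0,\dots,a_j,a,a_{j+1},\dots,a_l).
  \end{align*}
The operators $s_a$ and $I_\xi$ are odd, and the other two are even. The Cartan
homotopy formulas (\cite{Get}, \cite{Tsy}), applied to the $0$-cochain $a$, read
as follows in terms of graded commutators:
  \begin{equation}\label{eq:cartan}
  [\partial,s_a]=-\Lie_{\ad a},\qquad [\partial,J_a]=s_a+I_{\ad a}.
  \end{equation}
The first one is the analogue, on Hochschild chains, of the homotopy in
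\cite[Prop.~2.3]{FSS}. Together they give $[\partial,I_{\ad a}]=\Lie_{\ad a}$.
It is immediate from the definitions that
  \begin{equation}\label{eq:natural}
  [\Lie_\xi,s_a]=s_{\xi a},\qquad[\Lie_\xi,J_a]=J_{\xi a},\qquad
  s_1=0,\qquad J_1=\mathrm{id}.
  \end{equation}

\paragraph{The chains of weight zero of $K\Gamma$.}
Let $\CP(K\Gamma)^0$ be the subcomplex formed by the chains whose components are
combinations of tensors $(x^{\gamma_0},\dots,x^{\gamma_n})$ with
$\sum\gamma_i=0$. By the Hochschild--Kostant--Rosenberg theorem, $\mu$
identifies the homology of these chains for $b$ with the space
$\Lambda\Gamma_K$ of invariant forms on the torus, on which $\dd=0$. So $\mu$
also identifies the homology of $\CP(K\Gamma)^0$ with $\Lambda\Gamma_K$, and a
class in $\Lambda^j\Gamma_K$ has a representative with no components for $n<j$.

For $v\in V$ the derivation $\xi=\ad v$ of $A$ preserves $K\Gamma$, and
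$\Lie_\xi$ vanishes on $\CP(K\Gamma)^0$. Hence $I_\xi$ acts on the homology
$\Lambda\Gamma_K$. We claim that it acts as the contraction with $\omega(v)$. The
endomorphism $p:x^\gamma\mapsto x^{2\gamma}$ acts by $2^j$ on
$\Lambda^j\Gamma_K$ and satisfies $I_\xi p=2pI_\xi$, so $I_\xi$ maps
$\Lambda^j\Gamma_K$ into $\Lambda^{j-1}\Gamma_K$. This component is given by the
first term of $I_\xi$, which is the cap product with $\xi$. This proves the claim.

\subsection{The fundamental class in cyclic homology}

Choose a generator $\lambda$ of the top exterior power of $L$, with $\lambda=1$
if $L=0$, and put
  \[
  \chi=e^\beta\wedge\lambda\in\Lambda\Gamma_K .
  \]
This does not depend on the lift of $\beta$ to $\Lambda^2\Gamma_K$.

\begin{prop}\label{prop:class}
There are a Hochschild $d$-cycle $\sigma$ of $A$ and a cycle
$\tau\in\CP(K\Gamma)^0$ of the parity of $d$ such that $\mu(\tau)=\chi$, and such
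that $\sigma$ and $\tau$ have the same class in $\HC_d(A)$.
\end{prop}

\begin{proof}
Let $v_1,\dots,v_r$ be a basis of $V$ adapted to \eqref{eq:normal}. Introduce odd
variables $\eps_1,\dots,\eps_r$, which anticommute with each other and with the
odd operators. On $\Lambda(\eps)\ot\CP(A)$ consider
  \[
  s=\sum\eps_is_{v_i},\qquad J=\sum\eps_iJ_{v_i},\qquad
  I=\sum\eps_iI_{\ad v_i},\qquad \Lie=\sum\eps_i\Lie_{\ad v_i},
  \]
and put $\rho=\sum_{i<j}\delta(v_i,v_j)\eps_i\eps_j$. These operators are
nilpotent. From \eqref{eq:cartan} and \eqref{eq:natural} we get
  \[
  [\partial,s]=\Lie,\qquad[\Lie,s]=0,\qquad[\partial,J]=-s-I,\qquad
  [\Lie,J]=2\rho .
  \]
In particular $\partial e^{ts}=e^{ts}(\partial+t\Lie)$ for a scalar variable $t$.

Let $m=\rk\Gamma$. Choose a cycle $\theta\in\CP(K\Gamma)^0$ which represents a
generator of $\Lambda^m\Gamma_K$ and has no components for $n<m$. Put
  \[
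  c_t=\exp\bigl((t-1)I+(1-t^2)\rho\bigr)\,\theta .
  \]
This is a cycle of $\Lambda(\eps)\ot\CP(K\Gamma)^0$, polynomial in $t$ and killed
by $\Lie$. We compute
  \[
  \partial\bigl(e^{ts}Jc_t\bigr)=e^{ts}(\partial+t\Lie)Jc_t
  =e^{ts}(-s-I+2t\rho)c_t=-\frac{\dd}{\dd t}\bigl(e^{ts}c_t\bigr).
  \]
Integrating from $0$ to $1$, we see that the cycles $e^s\theta$ and
$e^{\rho-I}\theta$ are homologous.

We now take coefficients of $\eps_1\cdots\eps_r$. That of $e^s\theta$ is a cycle
of $\CP(A)$ with no components for $n<m+r=d$. Its component in $C_d(A)$ is
therefore a Hochschild cycle $\sigma$. Let $\tau$ be the coefficient of
$e^{\rho-I}\theta$. Then $\sigma$ and $\tau$ have the same class in $\HC_d(A)$,
and it remains to compute $\mu(\tau)$.

In homology $I$ acts as the sum of the contractions with the
$\eps_i\,\omega(v_i)$. The variables attached to $K^{2n}\oplus S^*$ occur only
in $\rho$. A monomial of $e^\rho$ which contains all of them also contains all
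the variables attached to $S$. So, up to a non-zero factor, we may compute with
the variables attached to $L^\perp$ alone. Number them $\eps_1,\dots,\eps_q$, and
choose $\gamma_1,\dots,\gamma_q\in\Gamma_K$ dual to the corresponding basis of
$L^\perp$. Up to a scalar, $\mu(\theta)=\gamma_1\cdots\gamma_q\lambda$. The
operator $e^{-I}$ acts as the algebra automorphism which fixes $L$ and sends
$\gamma_i$ to $\gamma_i-\eps_i$. Hence the class of $e^{\rho-I}\theta$ is
  \[
  e^{\rho(\eps)}\prod_{i=1}^q(\gamma_i-\eps_i)\,\lambda
  =e^{\rho(\gamma)}\prod_{i=1}^q(\gamma_i-\eps_i)\,\lambda ,
  \]
where the equality holds because each $\gamma_i-\eps_i$ annihilates the product.
As $\rho(\gamma)$ is a lift of $\beta$, the coefficient of $\eps_1\cdots\eps_q$
is $\pm\chi$. Rescaling $\theta$ finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to weight zero}\label{sect:weight}

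We want to read $\chi$ from the skew field, and in a way that applies to the
image of any lattice in $D^\times$. We begin with the commutative field $F$.

\begin{lem}\label{lem:res}
There are a homomorphism $\nu:F^\times\to\Gamma$ with $\nu(x^\gamma)=\gamma$ and
a linear map $\res:H^*_{\mathrm{dR}}(F)\to\Lambda\Gamma_K$ such that, for all
$j\geq0$ and $f_1,\dots,f_j\in F^\times$,
  \[
  \res(\dlog f_1\wedge\dots\wedge\dlog f_j)=\nu(f_1)\wedge\dots\wedge\nu(f_j).
  \]
\end{lem}

\begin{proof}
Bases of $\Gamma$, $Q$ and $\aa$ give generators $z_1,\dots,z_d$ of $F$. We embed
$F$ in the field of series in the $z_i$ with well ordered support in $\ZZ^d$, for
the lexicographic order. Write a differential form in the basis of products of
the $\dlog z_i$ and take the constant term of each coefficient. This gives a map
to $\Lambda K^d$ which kills the differentials of forms with series
coefficients.

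Every $f\in F^\times$ can be written as $cz^e(1+g)$, with $c\in K^\times$,
$e\in\ZZ^d$ and $g$ of positive order. Then $\dlog f=\dlog z^e+\dd\log(1+g)$. So
$\dlog f_1\wedge\dots\wedge\dlog f_j$ is sent to the exterior product of the
leading exponents. We obtain $\nu$ and $\res$ by composing with the projection
$\ZZ^d\to\Gamma$.
\end{proof}

\begin{prop}\label{prop:period}
There is a linear map $\Pi:\HC_d(D)\to\Lambda\Gamma_K$ with the following
property. Let $\Gamma'$ be a lattice and $\psi:\Gamma'\to D^\times$ a group
homomorphism, and define $M:\Gamma'\to\Gamma$ by
$M(\gamma)=\nu\bigl(\overline{\psi(\gamma)}\bigr)$. Then, for every cycle
$\tau'\in\CP(K\Gamma')^0$ of the parity of $d$,
  \[
  \Pi(\psi_*\tau')=\Lambda M\bigl(\mu(\tau')\bigr).
  \]
\end{prop}

\begin{proof}
Filter $CC(D)$ by the total degree of tensors. We obtain an exhaustive
filtration $(\F_w)_{w\in\ZZ}$ whose associated graded complex is $CC(\gr D)$.
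Since $\gr D$ is a localization of a smooth algebra, $\mu$ gives isomorphisms
\cite[Thm.~3.4.12]{Lod}
  \[
  \HC_j(\gr D)\cong\Omega^j/\dd\Omega^{j-1}\oplus H^{j-2}_{\mathrm{dR}}
  \oplus H^{j-4}_{\mathrm{dR}}\oplus\cdots .
  \]
For $j\geq d$ the first summand is $H^j_{\mathrm{dR}}$, because $\Omega^{j+1}=0$.
Contraction with the Euler derivation of $\gr D$ is a homotopy between zero and
the multiplication by the weight $w$. Hence
  \[
  H_j(\F_w/\F_{w-1})=0\qquad\text{for $j\geq d$ and $w\neq0$}.
  \]
The complex $CC(D)/\F_0$ is the union of the complexes $\F_w/\F_0$, $w>0$, so its
homology vanishes in degrees $d$ and $d+1$. It follows that
$H_d(\F_0)\to\HC_d(D)$ is bijective. We define $\Pi$ as the composition
  \[
  \HC_d(D)\cong H_d(\F_0)\to H_d(\F_0/\F_{-1})\subseteq\HC_d(\gr D)
  \xrightarrow{\ \mu\ }H^*_{\mathrm{dR}}(F)
  \xrightarrow{\ \res\ }\Lambda\Gamma_K .
  \]

If $\sum\gamma_i=0$, the tensor $(\psi(\gamma_0),\dots,\psi(\gamma_n))$ has total
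degree zero, whatever the degrees of its entries are. So $\psi_*\tau'$ gives a
cycle of $\F_0$. Its image in $\F_0/\F_{-1}$ is the image of $\tau'$ under the
algebra homomorphism $K\Gamma'\to\gr D$,
$x^\gamma\mapsto\overline{\psi(\gamma)}$. The formula now follows from the
naturality of $\mu$ and Lemma \ref{lem:res}.
\end{proof}

Take $\psi(\gamma)=x^\gamma$. Propositions \ref{prop:class} and
\ref{prop:period} give $\Pi(\sigma)=\chi\neq0$. By Proposition \ref{prop:top},
$\sigma$ is therefore a basis of $\HH_d(D)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the first theorem}\label{sect:proof}

The condition in Theorem \ref{thm:main} is sufficient by Proposition
\ref{prop:suff}. For the converse, let $\varphi:D'\to D$ be an isomorphism of
$K$-algebras. Proposition \ref{prop:top} shows that $d=d'$, and by Proposition
\ref{prop:suff} we may assume that both data are reduced. Define
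  \[
  M:\Gamma'\to\Gamma,\qquad
  M(\gamma)=\nu\bigl(\overline{\varphi(x^\gamma)}\bigr),
  \]
and define $M':\Gamma\to\Gamma'$ in the same way from $\varphi^{-1}$. We will
show that $M$ is an isomorphism of types.

\subsection{The lattice, the subspace $L$ and the bivector}

As $\sigma$ and $\sigma'$ are bases of the top Hochschild homology groups,
$\varphi_*\sigma'=c\sigma$ for some $c\in K^\times$. In $\HC_d(D)$ we have
$\varphi_*\sigma'=\varphi_*\tau'$ by Proposition \ref{prop:class}. Applying
$\Pi$, and arguing likewise with $\varphi^{-1}$, we obtain
  \begin{equation}\label{eq:key}
  \Lambda M(\chi')=c\,\chi,\qquad \Lambda M'(\chi)=c^{-1}\chi' .
  \end{equation}

\begin{lem}\label{lem:unit}
Suppose that $\dat$ is reduced, and let $T$ be an endomorphism of $\Gamma$ with
$\Lambda T(\chi)=\chi$. Then $\det T=\pm1$.
\end{lem}

\begin{proof}
The eigenvalues of $T$ are algebraic integers. There is a $T$-stable
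decomposition $\Gamma\ot\QQ=U\oplus U'$ such that the eigenvalues on $U$ are
units and those on $U'$ are not: group the irreducible factors of the
characteristic polynomial according to whether their constant term is $\pm1$.
For $j>0$, an eigenvalue of $T$ on $\Lambda^iU\ot\Lambda^jU'$ is a product of
algebraic integers one of which is not a unit, so it is different from $1$.
Hence $\chi\in\Lambda U_K$.

The two lowest components of $\chi$ are $\lambda$ and $\beta\wedge\lambda$. The
first gives $L\subseteq U_K$, and then the second gives
$\beta\in\Lambda^2(U_K/L)$. Since $\dat$ is reduced, $U'=0$.
\end{proof}

By \eqref{eq:key} the lemma applies to $MM'$ and to $M'M$. Therefore $M$ and $M'$
are isomorphisms of lattices. The components of lowest degree in the first
equality of \eqref{eq:key} give $\Lambda M(\lambda')=c\lambda$, so $M(L')=L$. The
next components give $(\Lambda^2M(\beta')-\beta)\wedge\lambda=0$, which means
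that $M$ carries $\beta'$ to $\beta$ in $\Lambda^2(\Gamma_K/L)$.

\subsection{The subspace $L_0$}

The class $\chi$ does not depend on $L_0$, so a different argument is needed
here.

\begin{lem}\label{lem:L0}
We have $M(L_0')\subseteq L_0$.
\end{lem}

\begin{proof}
Let $\widehat D$ be the completion of $D$ for the degree filtration. For
$a\in D^\times$, the operator $\Ad a-1:g\mapsto[a,g]a^{-1}$ lowers degrees by at
least one. So the series
  \[
  \log\Ad a=\sum_{j\geq1}\frac{(-1)^{j+1}}{j}(\Ad a-1)^j
  \]
defines a derivation of $\widehat D$. It lowers degrees by at least one, and it
induces on $\gr D$ the derivation $\bar a^{-1}\{\bar a,-\}$ of degree $-1$.

Let $\ell=\sum\ell_i\gamma_i\in L_0'$, with $\gamma_i\in\Gamma'$ and
$\ell_i\in K$. Put $a_i=\varphi(x^{\gamma_i})$ and
$\Delta=\sum\ell_i\log\Ad a_i$. The derivation $\Delta$ kills
$\varphi(K\Gamma')$. For $v\in V'$ we have
$x^{\gamma_i}vx^{-\gamma_i}=v-\gamma_i(v)$, so the series stops after one term
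and
  \[
  \Delta(\varphi(v))=-\sum\ell_i\gamma_i(v)=0 .
  \]
Thus $\Delta$ vanishes on $\varphi(A')$, and hence on $D$. Passing to $\gr D$, we
see that the closed form $\eta=\sum\ell_i\dlog\bar a_i$ vanishes on all the
derivations $\{f,-\}$. By Lemma \ref{lem:casimir} it belongs to $N$, so
$\eta=\tilde\ell+\dd q$ with $\tilde\ell\in\Gamma_K$ and $q\in Q$.

If $q\neq0$, take it as one of the coordinates of $F$. The form $\dd q$ has a
double pole along $q=\infty$, whereas $\eta$ and $\tilde\ell$, being combinations
of logarithmic differentials, have at most simple poles there. So $q=0$, and
$\eta=\tilde\ell\in N\cap\Gamma_K=L_0$. Finally
$M(\ell)=\res(\eta)=\tilde\ell$ by Lemma \ref{lem:res}.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}

By symmetry $M'(L_0)\subseteq L_0'$. Since $M$ and $M'$ are injective, $L_0$ and
$L_0'$ have the same dimension, and so $M(L_0')=L_0$. Hence $M$ is an isomorphism
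of types.

For the last assertion of the theorem, note that $L=0$ and $\beta=0$ hold exactly
when $\Gamma^t=0$. The data of Example 1 have this type. Conversely, a reduced
datum of this type has $\Gamma=0$, so it is one of them. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications}\label{sect:apps}

In this section $k$ is algebraically closed.

\subsection{Prime quotients of solvable enveloping algebras}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
The two skew fields are $D(\dat)$ and $D(\dat')$, and their centers are $K$ and
$K'$ by Lemma \ref{lem:casimir}. A $k$-isomorphism $D(\dat')\to D(\dat)$ is
therefore the same thing as a $k$-isomorphism $\vartheta:K'\to K$ together with
an isomorphism of $K$-algebras $D(\dat')\ot_{K',\vartheta}K\to D(\dat)$. The
source of the latter is the skew field of the datum obtained from $\dat'$ by
extending scalars along $\vartheta$. The result follows from Theorem
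\ref{thm:main}.
\end{proof}

Adding a Weyl algebra to a datum does not change its type. So we also obtain a
cancellation property.

\begin{cor}
Let $R$ and $R'$ be prime quotients of enveloping algebras of finite dimensional
solvable Lie algebras over $k$. If
$\Frac(R\ot_kA_n(k))\cong\Frac(R'\ot_kA_n(k))$ as $k$-algebras for some $n$, then
$\Frac R\cong\Frac R'$.
\end{cor}

\subsection{Lie algebras with an abelian ideal of codimension one}

Let $T$ be a non-zero endomorphism of $k^n$ and let $\g_T=kt\ltimes k^n$, with
$\ad t=T$ on $k^n$. We write $\Gamma_T$ for the subgroup of $k$ generated by the
eigenvalues of $T$.

\begin{cor}\label{cor:T}
The skew field $D(\g_T)$ is a Weyl skew field over its center if and only if $T$
is nilpotent, or $T$ is semisimple and $\Gamma_T$ is cyclic. In all other cases,
for a non-zero endomorphism $T'$ of $k^{n'}$, we have
$D(\g_T)\cong D(\g_{T'})$ over $k$ if and only if the following hold:
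\begin{itemize}
\item $n=n'$;
\item $T$ and $T'$ are both semisimple or both non-semisimple;
\item $\Gamma_{T'}=c\,\Gamma_T$ for some $c\in k^\times$.
\end{itemize}
\end{cor}

\begin{proof}
Extend $T$ to a derivation of $E=\Frac\Sym(k^n)$, so that
$D(\g_T)=\Frac E[t;T]$. Let $m=\rk\Gamma_T$.

Suppose first that $T$ is semisimple. Taking monomials in a basis of
eigenvectors, we write $E=\Frac K\Gamma_T$, where $K$ is killed by $T$ and is
purely transcendental of degree $n-m$ over $k$. The datum is $(Kt,0,\Gamma_T)$.
We find $\beta=0$ and $L=L_0=H_T$, where $H_T$ is the kernel of
$\Gamma_T\ot K\to K$. If $m=1$, then $H_T=0$. If $m\geq2$, the datum is reduced,
because $H_T$ is a non-zero hyperplane which meets $\Gamma_T$ trivially.

Suppose now that the nilpotent part $T_0$ of $T$ is not zero. Choose a Jordan
basis containing vectors $e$ and $e'$ with $T_0e=0$ and $T_0e'=e$, and put
$y=e'/e$, so that $Ty=1$. For each basis vector $f\neq e'$, the element
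$\sum_j(-y)^jT_0^jf/j!$ is an eigenvector of $T$, whose eigenvalue is that of the
block of $f$. These $n-1$ elements generate $E$ together with $y$. Taking
monomials in them, we get $E=\Frac(K[y]\ot_K K\Gamma_T)$, where $K$ is killed by
$T$ and is purely transcendental of degree $n-m-1$. The datum has
$V=Kt\oplus Ky$ and $\delta(t,y)=1$. If $m=0$, it is that of a Weyl algebra.
Otherwise $V_0=V_1=Ky$, so $L=\Gamma_T\ot K$, $L_0=H_T$ and $\beta=0$, and the
datum is reduced.

In every case $n+1$ is the sum of $d$ and the transcendence degree of $K$. The
hyperplanes $H_T$ are defined over $k$, so $\vartheta$ plays no role in Theorem
\ref{thm:lie}. An isomorphism $\Gamma_T\to\Gamma_{T'}$ carries $H_T$ to $H_{T'}$
exactly when it is the multiplication by an element of $k^\times$. The corollary
follows.
\end{proof}

For $n=2$ we obtain the classification considered in \cite{ADL}, with no
condition on the isomorphism.

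\begin{cor}
Let $\alpha,\alpha'\in k\setminus\QQ$. Then $D(\g_\alpha)\cong D(\g_{\alpha'})$
over $k$ if and only if $\alpha'=(a\alpha+b)/(c\alpha+e)$ for some integers with
$ae-bc=\pm1$.
\end{cor}

\begin{proof}
This is the condition for $\ZZ+\ZZ\alpha$ and $\ZZ+\ZZ\alpha'$ to be homothetic.
\end{proof}

\subsection{A family distinguished by the bivector}

Let $\g$ have basis $p_1$, $p_2$, $x_1$, $x_2$, $z$, with non-zero brackets
  \[
  [p_1,x_1]=x_1,\qquad[p_2,x_2]=x_2,\qquad[p_1,p_2]=z .
  \]
For $c\in k$, inverting $x_1$ and $x_2$ in $\U(\g)/(z-c)$ gives the datum with
$V=kp_1\oplus kp_2$, $\delta(p_1,p_2)=c$ and
$\Gamma=\ZZ\gamma_1\oplus\ZZ\gamma_2$, where $\gamma_1,\gamma_2$ is the dual
basis. Here $L=0$ and $\beta=c\,\gamma_1\wedge\gamma_2$. By Theorem
\ref{thm:main}, the skew fields of $\U(\g)/(z-c)$ and $\U(\g)/(z-c')$ are
isomorphic if and only if $c'=\pm c$, and only $c=0$ gives a Weyl skew field. The
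same computation over $K=k(z)$ shows that $D(\g)$ is not a Weyl skew field over
its center.

\begin{remark}
In this family all the weights are integral and linearly independent. The skew
fields therefore cannot be separated by the linear relations among the weights,
which suffice for the algebras $\g_\alpha$. It is the second component
$\beta\wedge\lambda$ of the fundamental class that separates them.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
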